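\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\zb}{{\bar z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\no}{\noindent}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
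\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The conformal limit at irregular singular points]{Iwasawa factorization and Gaiotto's conformal limit at irregular singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaiotto conjectured that the flat connections of the Hitchin section become opers in a scaling limit. We prove this in the presence of irregular singular points, including convergence of the Stokes data, for every simple Lie algebra and two classes of Higgs fields: cyclic ones on any curve, and all polynomial ones with cyclic leading term.

In the polynomial case the Stokes data is a convergent power series in a fractional power of the scaling parameter. In contrast with the case of a compact curve, the limiting oper can differ from the standard quantization of the Higgs field.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

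A Higgs field $\theta\,dz$ in the Hitchin section gives rise to two kinds of flat connection. The first is an oper, which is holomorphic and can be written down directly. The second requires the solution $H_R$ of Hitchin's equation for $R\theta$, where $R>0$. Its flat sections satisfy
\begin{equation}\label{conf}
\Psi_z=\big(\hbar^{-1}\theta-H_R^{-1}(H_R)_z\big)\Psi,\qquad
\Psi_\zb=\hbar R^2H_R^{-1}\theta^*H_R\,\Psi .
\end{equation}
Gaiotto \cite{Ga} conjectured that (\ref{conf}) tends to an oper as $R\to0$ with $\hbar$ fixed. This is the conformal limit.

For compact curves the conjecture was proved by Dumitrescu, Fredrickson, Kydonakis, Mazzeo, Mulase and Neitzke \cite{DF}. It was extended beyond the Hitchin section by Collier and Wentworth \cite{CW}, and to regular singular points by Collier, Fredrickson and Wentworth \cite{CFW}. However, Gaiotto's basic examples, such as Schr\"odinger operators with polynomial potential, have irregular singular points, and there the prediction is about Stokes data. Related predictions were tested numerically in \cite{DN}. We know of no proof in the irregular case, apart from the homogeneous examples mentioned below.

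The difficulty is that two limits have to be interchanged. If $\xi\to\infty$ is the natural flat coordinate at the pole, the oper is visible where $|\xi|\ll1/R$, whereas the Stokes data of (\ref{conf}) is defined where $|\xi|\gg1/R$.

Our starting point is an idea of Guest, Its and Lin \cite{GIL}. They used the Iwasawa factorization to compare the flat connection of a solution of the tt*-Toda equations with a simpler holomorphic connection. The positive factor is regular where the spectral parameter $\la$ vanishes, and homogeneity carries information from $\la=0$ to all $\la$. Hence the two connections have the same Stokes data (\cite{GIL}, Corollary 4.3; see \cite{GH} for general Lie algebras). This can be read as the conformal limit for a homogeneous Higgs field, where nothing depends on $R$. We shall restore homogeneity for the other Higgs fields, by giving weights to their coefficients and treating the conjugate coefficients as independent variables.

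\medskip
\no{\em Polynomial Higgs fields.}

Let $\g$ be a complex simple Lie algebra with Coxeter number $h$. Consider the Higgs fields $\theta_A$ on $\C$ whose top differential is $z^k+\cdots$, with arbitrary terms of lower weight in all the differentials. Here $A$ is the vector of lower coefficients, and $t\cdot A$ denotes weighted scaling. Put $N=h+k$ and $\hbar=1$. We prove (Theorem \ref{plane}) that there is a holomorphic map $\cS$ such that
\[
\boxed{\begin{matrix}\text{Stokes data of (\ref{conf})}\\ \cS(A,\,R^{2/N}\!\cdot\bar A)\end{matrix}}
\ \xrightarrow{\ R\to0\ }\
\boxed{\begin{matrix}\text{Stokes data of the oper}\\ \cS(A,0)\end{matrix}}
\]
Thus the limit is the first term of a convergent series. Expansions of this kind appear in physics as conformal perturbation theory (\cite{LZ}, \cite{HISS}).

\medskip
\no{\em The limiting oper.}

The limit is $\Psi_z=(\theta_A-U^{-1}U_z)\Psi$. Here $U$ is unipotent and polynomial in $z$ and $A$, and it comes from the holomorphic data of the Iwasawa factorization. For cyclic Higgs fields $U=1$. By analogy with \cite{DF} one would expect that $U$ can always be omitted, but this is false for $\mathfrak{sl}_4$ (Proposition \ref{correction}).

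\medskip
\no{\em Other curves.}

For cyclic Higgs fields we prove the conjecture on every punctured curve (Theorem \ref{curves}). For $\mathfrak{sl}_2$ this covers all quadratic differentials whose poles have order at least two, one of them irregular. In particular it covers the Mathieu operator.

\medskip
We do not treat non-cyclic Higgs fields on curves other than $\C$, or with non-cyclic leading term, and we do not find $U$ in closed form. For the opposite limit $R\to\infty$, see \cite{LTW} and \cite{Ma}.

Section \ref{prelim} introduces the connections and their Stokes data. In section \ref{hol} we deform the tt*-Toda solution and find its holomorphic data. Section \ref{stokes} proves the conjecture on $\C$, section \ref{oper} examines the limit, and section \ref{other} treats the other curves.

\section{Preliminaries: connection forms and Stokes data}\label{prelim}

\subsection{The Hitchin section}\

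Let $G$ be the adjoint group of $\g$, and let $X\mapsto X^*$ be the Hermitian adjoint for a compact real form. We use matrix notation. Let $\al_1,\dots,\al_n$ be the simple roots and $\al_0$ the lowest root, identified with elements of the real Cartan subalgebra by an invariant inner product. Define $x_0$ by $\al_i(x_0)=1$ for $i\ge1$. Choose root vectors $e_0,\dots,e_n$ so that $e=e_1+\cdots+e_n$ satisfies $[e,e^*]=2x_0$. Then $[e_i,e_i^*]=\nu_i\al_i$ with $\nu_i>0$.

We need the following facts from \cite{Ko} and \cite{Hi}. The kernel of $\ad e^*$ has a basis $F_1,\dots,F_n$ with $[x_0,F_j]=(1-d_j)F_j$, where $F_n=e_0$ and $d_n=h$. Every element
\[
\theta=e+\textstyle\sum_jq_jF_j
\]
is regular, and $\La=e+e_0$ is also semisimple. There is an involution $\sigma$, commuting with $*$, such that $\sigma e=-e$ and $\sigma F_j=-F_j$. Its $\pm1$ eigenspaces $\kk,\pp$ satisfy $\dim\pp-\dim\kk=n$.

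For $X\in\pp$, the dimensions of the centralizers of $X$ in $\pp$ and in $\kk$ also differ by $n$ (\cite{KR}, Proposition 5). Hence
\begin{equation}\label{inj}
\text{$\ad X$ is injective on $\kk$ if $X\in\pp$ is regular.}
\end{equation}

The Hitchin section consists of the Higgs fields $\theta\,dz$, where $q_j\,dz^{d_j}$ are holomorphic differentials. A change of coordinate $z\to\xi$ acts by the gauge transformation $(d\xi/dz)^{x_0}$. The system
\begin{equation}\label{lax}
\Psi_z=(\la^{-1}\theta-H^{-1}H_z)\Psi,\qquad \Psi_\zb=\la H^{-1}\theta^*H\Psi
\end{equation}
is compatible if and only if $(H^{-1}H_z)_\zb=[\theta,H^{-1}\theta^*H]$. A positive Hermitian solution $H$ is a harmonic metric.

Replacing $(\theta,\la)$ by $(R\theta,\hbar R)$ gives (\ref{conf}). The constant gauge transformation $\hbar^{x_0}$ replaces $(q_j,\hbar,R)$ by $(\hbar^{-d_j}q_j,1,|\hbar|R)$. So we put $\hbar=1$ from now on, and call the system $\nabla_R$.

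Below, $C$ and $c$ denote positive constants whose values may change.

\subsection{Cyclic Higgs fields}\

If $\theta=e+qe_0$ and $H=e^{2w}$, with $w$ in the real Cartan subalgebra, we obtain the Toda equations
\begin{equation}\label{toda}
2w_{z\zb}=\sum_{i=0}^nc_i\al_i,\qquad
c_0=\nu_0|q|^2e^{2\al_0(w)},\quad c_i=\nu_ie^{2\al_i(w)}\ \ (i\ge1).
\end{equation}
Put $\cE=\sum c_i$. When $q=1$ there is a unique constant solution $u_0$, the minimum point of $\cE$. The next two lemmas are of a standard type (cf.\ \cite{LM} for $\mathfrak{sl}_{n+1}$).

\begin{lemma}\label{upper}
Let $w$ solve (\ref{toda}) on the disc $|z|<\rho$.

\no(i) $\cE(0)\le C(\rho^{-2}+\sup|q|^{2/h})$.

\no(ii) If $q=1$ and $\rho\ge1$, then $w-u_0$ and each of its derivatives is $O(e^{-c\rho})$ at $0$.

\no The constants do not depend on $w$, $q$ or $\rho$.
\end{lemma}

\begin{proof}
(i) We have $\Delta\log\cE\ge\cE^{-1}\sum c_i\Delta\log c_i=4\cE^{-1}|\sum c_i\al_i|^2$. The only linear relation among the $\al_i$ is $\sum m_i\al_i=0$, where $m_i>0$, $m_0=1$ and $\sum m_i=h$. The product $\prod c_i^{m_i/h}$ is a constant multiple of $|q|^{2/h}$. So the vector $(c_i/\cE)$ stays away from $(m_i/h)$ wherever $\cE\ge C|q|^{2/h}$, and there $\Delta\log\cE\ge c\,\cE$. Now consider the point at which $(\rho^2-|z|^2)^2\cE$ is largest, after shrinking the disc slightly if necessary. There either $\cE\le C|q|^{2/h}$, or $c\,\cE\le8\rho^2(\rho^2-|z|^2)^{-2}$. This gives (i).

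(ii) Put $u=w-u_0$. By (i), every $\al_i(u)$ is bounded above on $|z|\le\rho-\frac12$, so $u$ is bounded there. Moreover $\langle u,\Delta u\rangle$ is a positive combination of the terms $\al_i(u)(e^{2\al_i(u)}-1)$, so $\Delta|u|^2\ge c|u|^2$. Compare with a Bessel function $I_0$, and apply interior elliptic estimates.
\end{proof}

\begin{lemma}\label{exist}
Let $Y$ be a compact curve minus a non-empty finite set. Let $q$ be holomorphic on $Y$, with a pole of order at least $h$ at each puncture. Then (\ref{toda}) has exactly one solution on $Y$, and $\sigma w=w$.
\end{lemma}

\begin{proof}
The flat metric $|q|^{2/h}$ is complete. By Lemma \ref{upper}(ii), applied to immersed flat discs, every solution is asymptotic to $u_0+\frac1hx_0\log|q|$ at the punctures. The norm of the difference of two solutions is subharmonic and tends to $0$. This proves uniqueness, and hence $\sigma w=w$.

For existence, fix a smooth $w^0$ which equals $u_0+\frac1hx_0\log|q|$ near the punctures. On an exhaustion of $Y$, solve the Dirichlet problems with boundary value $w^0$ by minimizing the convex energy. The functions $w-w^0$ are uniformly bounded on fixed circles around the punctures, by Lemma \ref{upper}(ii). On the compact region which these circles enclose, $\Delta|w-w^0|\ge-C$. So the solutions are locally bounded, and a subsequence converges.
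\end{proof}

\subsection{Stokes flags}\

Near an irregular singular point, all our systems can be written as
\begin{equation}\label{model}
d\Psi=(\La\,d\xi+\beta)\Psi,\qquad \xi\to\infty,
\end{equation}
where $\beta$ is a small $1$-form. We call a direction $\phi=\arg\xi$ regular if $\re\al(e^{i\phi}\La)\ne0$ for each root $\al$ of the Cartan subalgebra containing $\La$. The intervals of regular directions are the Stokes sectors.

Along a regular ray the flat sections are filtered by their rate of growth. This gives a flat section of the bundle of flag manifolds of $G$, the {\em Stokes flag}. The monodromy, together with one Stokes flag for each sector, constitutes the Stokes data (see \cite{Bo}). We fix one direction $\phi$ in each sector, and record the flags in the fibre over a base point.

Let $\mathfrak n$ be the sum of the root spaces with $\re\al(e^{i\phi}\La)>0$, and let $\mathfrak b$ be the opposite Borel subalgebra. Give $\mathfrak n$ a norm for which the root spaces are orthogonal, and put
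\[
\cO=\{\exp(\zeta)\mathfrak b\ |\ \zeta\in\mathfrak n,\ |\zeta|\le1\}.
\]

\begin{lemma}\label{flag}
There exist $\epsilon>0$ and a closed cone $\cC$, with $e^{i\phi}$ in its interior, such that the following holds. Let (\ref{model}) be compatible on $\xi_0+\cC$, with $|\beta|\le\epsilon|d\xi|$. Then the Stokes flag takes values in $\cO$ on $\xi_0+\cC$. It is the only flat flag which lies in $\cO$ along an unbounded sequence of points of $\xi_0+\cC$. It depends continuously on $\beta$ under locally uniform convergence, and holomorphically on holomorphic parameters.
\end{lemma}

\begin{proof}
Along a segment with direction $e^{i\phi'}\in\cC$, a flat flag satisfies
\[
\zeta'=[e^{i\phi'}\La,\zeta]+v(\zeta),\qquad \|v\|_{C^1(\cO)}\le C\epsilon.
\]
If $\cC$ is narrow, the linear term expands at a definite rate. So, for small $\epsilon$, the backward flow preserves $\cO$ and contracts distances in $\cO$ exponentially.

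Let $\cB_m$ be the flat flag with $\zeta=0$ at $\xi_0+me^{i\phi}$. For each $\xi$, this point lies in $\xi+\cC$ when $m$ is large. Hence $\cB_m(\xi)$ converges, at a rate independent of $\beta$, and the limit $\cB$ satisfies $|\zeta|\le C\epsilon$. Uniqueness follows from the contraction. The dependence on parameters follows from the uniformity of the limit.

In a fundamental representation, the solutions in the line fixed by $\cB$ grow at a rate within $C\epsilon$ of the smallest real part of an eigenvalue of $e^{i\phi}\La$. The wedge product of two independent solutions grows at least at the sum of the two smallest real parts, minus $C\epsilon$. So all other solutions grow faster, and $\cB$ is the Stokes flag.
\end{proof}

\section{Holomorphic data near a tt*-Toda solution}\label{hol}

Fix $k\ge1$ and put $N=h+k$. Let $\cA$ be the space of vectors $a=(a_{j,m})$, indexed by the pairs with $m\ge0$ and
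\[
p_{j,m}=kd_j-hm>0.
\]
Put $r\cdot a=(r^{p_{j,m}}a_{j,m})$ for $r\in\C^*$. For $a,b\in\cA$ define
\[
\theta_a(z)=e+z^ke_0+\sum a_{j,m}z^mF_j,\qquad
\tilde\theta_b(y)=e^*+y^ke_0^*+\sum b_{j,m}y^mF_j^*.
\]
Then $\theta_a(z)^*=\tilde\theta_{\bar a}(\zb)$, and
\begin{equation}\label{hom}
\begin{aligned}
\theta_{r\cdot a}(r^hz)&=r^k\Ad(r^{-kx_0})\,\theta_a(z),\\
\tilde\theta_{r^{-1}\cdot b}(r^{-h}y)&=r^{-k}\Ad(r^{-kx_0})\,\tilde\theta_b(y).
\end{aligned}
\end{equation}

In sections \ref{hol}--\ref{oper}, $w$ denotes the solution of (\ref{toda}) on $\C$ with $q=z^k$. By uniqueness it is radial. It is the global solution of the tt*-Toda equations with holomorphic data $z^k,1,\dots,1$. At infinity, $w-u_0-\frac khx_0\log|z|$ decays exponentially, together with its derivatives.

We replace $\theta^*$ in (\ref{lax}) by $\tilde\theta_b(\zb)$, with $b$ independent of $a$:
\begin{equation}\label{clax}
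\Psi_z=(\la^{-1}\theta_a-H^{-1}H_z)\Psi,\qquad \Psi_\zb=\la H^{-1}\tilde\theta_bH\Psi .
\end{equation}
(A complexification of this kind is studied on compact surfaces in \cite{ES}.) The compatibility condition is
\begin{equation}\label{chit}
(H^{-1}H_z)_\zb=[\theta_a,H^{-1}\tilde\theta_bH].
\end{equation}
The metric $\langle z\rangle^{2k/h}|dz|^2$, where $\langle z\rangle^2=1+|z|^2$, has bounded geometry. Let $C^{m,1/2}$ denote its uniform H\"older spaces of $\kk$-valued functions.

\begin{proposition}\label{deform}
There is a polydisc $\cD\subset\cA$ about $0$ and a bounded holomorphic map $\chi:\cD\times\cD\to C^{2,1/2}$, with $\chi(0,0)=0$, such that $H=e^we^\chi e^w$ solves (\ref{chit}). For $|r|=1$,
\begin{equation}\label{rot}
H(r^hz;\,r\cdot a,\,r^{-1}\cdot b)=\Ad(r^{-kx_0})H(z;a,b).
\end{equation}
If $b=\bar a$, then $H$ is the unique harmonic metric for $\theta_a$ which is fixed by $\sigma$ and lies at bounded distance from $e^{2w}$.
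\end{proposition}

These conditions select the metric which wild nonabelian Hodge theory assigns to the Hitchin section (\cite{BB}, \cite{FN}).

\begin{proof}
Put $\Phi_a=\Ad(e^w)\theta_a$, $\tilde\Phi_b=\Ad(e^{-w})\tilde\theta_b$, $D=\partial_z+\ad w_z$ and $\bar D=\partial_\zb-\ad w_\zb$. Then (\ref{chit}) becomes
\[
\bar D(e^{-\chi}De^\chi)+2w_{z\zb}-[\Phi_a,e^{-\chi}\tilde\Phi_be^\chi]=0.
\]
As $p_{j,m}>0$, the functions $\Phi_a,\tilde\Phi_b,w_z$, divided by $\langle z\rangle^{k/h}$, are bounded in all the H\"older norms. So the left side, divided by $\langle z\rangle^{2k/h}$, is a holomorphic map $C^{2,1/2}\times\cA\times\cA\to C^{0,1/2}$.

Write $\Phi=\Phi_0$. Since $[\bar D,D]=\ad[\Phi,\Phi^*]$, the linearization in $\chi$ at the origin is
\begin{equation}\label{lin}
\cL=\tfrac12(D\bar D+\bar DD)-V,\qquad
V=\tfrac12(\ad\Phi\ad\Phi^*+\ad\Phi^*\ad\Phi).
\end{equation}
The first term is a quarter of the Laplacian of a unitary connection. The elements $\langle z\rangle^{-k/h}\Phi(z)$ lie in a compact set of regular elements of $\pp$, since at infinity they approach the circle $\Ad(e^{u_0})(e+e^{i\gamma}e_0)$. By (\ref{inj}), $V\ge c\langle z\rangle^{2k/h}$ on $\kk$. Therefore
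\[
\Delta|\chi|^2\ge8\re\langle\cL\chi,\chi\rangle+8c\langle z\rangle^{2k/h}|\chi|^2 .
\]
A bounded subharmonic function on $\C$ is constant, so $\cL$ is injective. The same inequality gives a uniform sup estimate for Dirichlet problems on large discs. Together with the Schauder estimates, this shows that $\langle z\rangle^{-2k/h}\cL$ is surjective. The implicit function theorem now gives $\chi$.

Its uniqueness clause gives (\ref{rot}), by (\ref{hom}). It also gives $\chi(a,b)^*=\chi(\bar b,\bar a)$, because $H^*$ solves (\ref{chit}) for the pair $(\bar b,\bar a)$. Thus $H$ is a harmonic metric when $b=\bar a$.

If $H'$ is another one with the stated properties, then $\operatorname{tr}H^{-1}H'$ is bounded and subharmonic, hence constant. This forces $H^{-1}H'$ to commute with $\theta_a$ (\cite{Si}, Lemma 3.1). Its logarithm lies in $\kk$, so it vanishes by (\ref{inj}).
\end{proof}

\begin{proposition}\label{analytic}
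After shrinking $\cD$, there is a $\delta>0$ and a holomorphic map $\cH$ on $\{|z|,|y|<2\delta\}\times\cD\times\cD$ such that $H=\cH(z,\zb,a,b)$. It extends holomorphically to an open set containing $\{y=0,\ b=0\}$, on which
\begin{equation}\label{cstar}
\cH(r^hz,\,r^{-h}y,\,r\cdot a,\,r^{-1}\cdot b)=\Ad(r^{-kx_0})\cH(z,y,a,b)
\end{equation}
for all $r\in\C^*$. Moreover
\[
\cH(z,0,a,0)=e^{2w(0)}U(z,a),
\]
where $U$ is polynomial and takes values in the unipotent group of the negative roots. If $\theta_a$ is cyclic then $U=1$.
\end{proposition}

\begin{proof}
The equation for $\chi$ can be solved for $\chi_{z\zb}$. As $\chi$ is holomorphic in $(a,b)$, we may add to $\chi_{z\zb}$ the Laplacian of $\chi$ in those variables. The result is an analytic elliptic system in $(z,a,b)$, so $\chi$ is real analytic in all variables \cite{Mo}. Its Taylor series at the origin defines $\cH$.

By (\ref{rot}), each term of the series satisfies (\ref{cstar}). We use (\ref{cstar}) to extend $\cH$ to the union of the orbits of the polydisc. The variables $z,a$ have positive weights, so this union contains $\{y=0,\ b=0\}$.

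On that subspace only finitely many monomials occur, because $\Ad(r^{-kx_0})$ has finitely many weights on matrices. Also $\Ad(r^{-kx_0})U\to1$ as $r\to0$, which characterizes the stated unipotent group.

Suppose finally that $\theta_a$ and $\tilde\theta_b$ are cyclic. Then (\ref{chit}) is invariant under $\Ad(e^{2\pi ix_0/h})$. By uniqueness $\chi$ lies in the Cartan subalgebra, so $U=1$.
\end{proof}

\begin{definition}
For $A\in\cA$, let $\omega_A$ be the holomorphic system
\[
\Psi_z=(\theta_A-U^{-1}U_z)\Psi,\qquad U=U(z,A).
\]
\end{definition}

Its matrix is $e$ plus a combination of negative root vectors, so $\omega_A$ is an oper.

\begin{remark}\label{iwasawa}
Let $F$ solve (\ref{clax}) near $z=0$, with $F(0)=1$, and replace $\zb$ by $y$. Integrating first along $y=0$, and then in the $y$-direction, gives $F=F_+L$. Here $L=F|_{y=0}$ is holomorphic in $z$, and $F_+$ is entire in $\la$. For $b=\bar a$, in a unitary frame, $L=F_+^{-1}F$ is the Iwasawa factorization of \cite{DPW} and \cite{GIL}. (Restriction to $y=0$ is Wu's method \cite{Wu} of finding the holomorphic data.) So $\omega_A$ is the holomorphic data at $b=0$. The constant $e^{2w(0)}$ is the one which is evaluated by gamma functions in type $A$ in \cite{GIL} and \cite{GIL2}.
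\end{remark}

\section{Stokes data for polynomial Higgs fields}\label{stokes}

In this section the base point is $z=0$. The metric $H_R$ is the harmonic metric for $R\theta_A$ which is fixed by $\sigma$ and lies at bounded distance from $e^{2w}$. We shall see that it exists and is unique for small $R$.

\begin{theorem}\label{plane} {\em (Conformal limit on $\C$)}
For each chosen direction $\phi$ there is a holomorphic map $\cS_\phi$, from a neighbourhood of $\cA\times\{0\}$ in $\cA\times\cA$ to the flag manifold, such that the following hold for every $A\in\cA$.

\no(i) As $R\to0$, $\nabla_R$ converges to the oper $\omega_A$, smoothly on compact sets.

\no(ii) For all small $R$, the Stokes flag of $\nabla_R$ is $\cS_\phi(A,R^{2/N}\!\cdot\bar A)$.

\no(iii) The Stokes flag of $\omega_A$ is $\cS_\phi(A,0)$.

\no In particular, the Stokes flags of $\nabla_R$ are convergent power series in $R^{2/N}$. They differ from those of $\omega_A$ by $O(R^{2p/N})$, where $p$ is the least weight of a non-zero coefficient of $A$.
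\end{theorem}

The proof has three steps. We embed $\nabla_R$ in a family $\nabla(A,B,t)$. We show that the Stokes flags of this family do not depend on $t$. Then we put $B=0$ and let $t\to0$, which corresponds to letting $\la\to0$ in Proposition 4.2 of \cite{GIL}.

Write $Z$ for the independent variable of (\ref{clax}). Let $t>0$, and take
\begin{equation}\label{param}
(a,b,\la)=(t\cdot A,\ t^{-1}\cdot B,\ t^N),\qquad a,b\in\cD.
\end{equation}
Let $\nabla(A,B,t)$ be the system satisfied by $t^{kx_0}\Psi(t^hz)$, where $\Psi(Z)$ solves (\ref{clax}). By (\ref{hom}) and (\ref{cstar}), on the disc $t^h|z|<2\delta$ it is
\begin{equation}\label{family}
d\Psi=\big[(\theta_A-\cH^{-1}\cH_z)\,dz+\cH^{-1}\tilde\theta_B(y)\cH\,dy\big]\Psi,
\qquad y=t^{2h}\zb,
\end{equation}
where $\cH=\cH(z,y,A,B)$.

Let $R=t^N$. By (\ref{hom}), $R\theta_A\,dz=\Ad(t^{kx_0})\theta_{t\cdot A}(Z)\,dZ$ with $Z=t^hz$. So Proposition \ref{deform} gives, for small $R$,
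\[
H_R=t^{-kx_0}H(t^hz;\,t\cdot A,\,t\cdot\bar A)\,t^{-kx_0},
\]
and therefore
\begin{equation}\label{embed}
\nabla_R=\nabla(A,\,t^2\cdot\bar A,\,t).
\end{equation}

\begin{proposition}\label{iso}
There is a $t_0>0$ such that, for $t<t_0$, the Stokes flag of $\nabla(A,B,t)$ is holomorphic in $(A,B)$ and independent of $t$.
\end{proposition}

\begin{proof}
Apply the gauge transformation $Z^{kx_0/h}$ to (\ref{clax}), and put $\Xi=\frac hNZ^{N/h}$. We have
\begin{equation}\label{lead}
\Ad(Z^{kx_0/h})\theta_a\,dZ=\Big(\La+\sum a_{j,m}Z^{-p_{j,m}/h}F_j\Big)d\Xi .
\end{equation}
On $|Z|\ge\delta$, the element $Z^{kx_0/h}e^{-w}$ and its inverse are bounded. So the $C^1$ bound on $\chi$ gives, uniformly in $a$ and $b$,
\begin{equation}\label{outer}
\big|\Ad(Z^{kx_0/h})H^{-1}H_Z\big|+\big|\Ad(Z^{kx_0/h})H^{-1}\tilde\theta_bH\big|\le C|Z|^{k/h}.
\end{equation}
Thus, for $|\la|\le1$, the system has the form (\ref{model}) in the coordinate $\xi=\Xi/|\la|$, with
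\[
|\beta|\le C\big(|Z|^{-1/h}+|\la|+|\arg\la|\big)|d\xi|.
\]
By Lemma \ref{flag}, the Stokes flag $\cB(a,b,\la)$ at $Z=0$ is holomorphic for $a,b\in\cD$ and $\la$ in a sector $0<|\la|<\epsilon'$, $|\arg\la|<\epsilon'$. We take $t_0^N=\epsilon'$.

We claim that, for $r$ near the positive real axis,
\begin{equation}\label{flaghom}
\cB(r\cdot a,\,r^{-1}\cdot b,\,r^N\la)=r^{-kx_0}\,\cB(a,b,\la)
\end{equation}
whenever both sides are defined. Suppose first that $|r|=1$ and $r$ is close to $1$. By (\ref{hom}) and (\ref{rot}), the rotation $Z\mapsto r^hZ$ and the gauge transformation $r^{-kx_0}$ carry one system to the other. In the gauge used above this leaves $\cO$ unchanged and rotates the cone slightly. So (\ref{flaghom}) follows from the uniqueness in Lemma \ref{flag}.

Both sides of (\ref{flaghom}) are holomorphic in $r$, and the admissible values of $\log r$ form a rectangle. This proves the claim. The flag of $\nabla(A,B,t)$ is $t^{kx_0}\cB(t\cdot A,t^{-1}\cdot B,t^N)$, and by (\ref{flaghom}) it does not depend on $t$.
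\end{proof}

We define $\cS_\phi(A,B)$ to be this flag. Its domain is the set of $(A,B)$ for which (\ref{param}) holds with some $t<t_0$. This set is open and contains $\cA\times\{0\}$.

\begin{proposition}\label{axis}
$\cS_\phi(A,0)$ is the Stokes flag of $\omega_A$.
\end{proposition}

\begin{proof}
Apply the gauge transformation $z^{kx_0/h}$ to $\nabla(A,0,t)$, and put $\xi=\frac hNz^{N/h}$. We shall show that the result has the form (\ref{model}), with
\begin{equation}\label{uniform}
|\beta|\le C\big(|z|^{-1/h}+t^N\big)|d\xi|\qquad(|z|\ge z_0),
\end{equation}
where $C$ and $z_0$ do not depend on small $t$.

By (\ref{lead}), the term $\theta_A$ contributes $O(|z|^{-1/h})$ to $\beta$. The derivative of the gauge transformation contributes $O(|z|^{-N/h})$. There remain the two terms which involve $H$.

If $t^h|z|\ge\delta$, these are $O(t^N)|d\xi|$ by (\ref{outer}), because $\Xi=t^N\xi$.

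If $t^h|z|\le\delta$, we use (\ref{family}). Choose $r$ with $r^hz=\delta$. Then $|r^{-h}y|=|zy|/\delta\le\delta$, and $r\cdot A$ is close to $0$ when $z_0$ is large. So $(r^hz,r^{-h}y,r\cdot A,0)$ stays in a fixed compact subset of the original polydisc. Since $r^{-kx_0}=(z/\delta)^{kx_0/h}$, formulae (\ref{hom}) and (\ref{cstar}) give
\[
\big|\Ad(z^{kx_0/h})\cH^{-1}\cH_z\big|\le C|z|^{-1},\qquad
\big|\Ad(z^{kx_0/h})\cH^{-1}\tilde\theta_0\cH\big|\le C|z|^{-k/h}.
\]
Also $|dy|=t^{2h}|dz|\le\delta^2|z|^{-2}|dz|$. This proves (\ref{uniform}).

Thus Lemma \ref{flag} applies to $\nabla(A,0,t)$ on one fixed set $\xi_0+\cC$, for all small $t$. By (\ref{family}), these systems converge to $\omega_A$ on compact sets as $t\to0$. So their Stokes flags converge to that of $\omega_A$. But each of these flags is equal to $\cS_\phi(A,0)$.
\end{proof}

\no{\em Proof of Theorem \ref{plane}.}\ \
By (\ref{embed}), $\nabla_R$ is the system (\ref{family}) with $B=t^2\cdot\bar A$ and $y=t^{2h}\zb$, where $t=R^{1/N}$. Letting $t\to0$ gives (i). Statement (ii) follows from (\ref{embed}) and Proposition \ref{iso}, and (iii) is Proposition \ref{axis}. \qed

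\section{The limiting oper}\label{oper}

An oper on $\C$ has a unique normal form $e+\sum\hat q_jF_j$ under unipotent gauge transformations \cite{DS}. On a compact curve the conformal limit has $\hat q_j=q_j$ in Fuchsian coordinates \cite{DF}. By Proposition \ref{analytic}, the same holds on $\C$ for cyclic Higgs fields. We now show that it fails in general.

Let $\g=\mathfrak{sl}_4$, with $e=\sqrt3E_{12}+2E_{23}+\sqrt3E_{34}$ and $e_0=E_{41}$, where the $E_{ij}$ are the elementary matrices.

\begin{proposition}\label{correction} {\em (A correction to the standard oper)}
Let $k\ge5$, and let $\theta=e+az^2e^*+z^ke_0$ with $a\in\C$. The conformal limit has the normal form
\[
e+az^2e^*+(z^k+\gamma a)e_0+O(a^2),\qquad\gamma\ne0.
\]
\end{proposition}

\begin{proof}
Write $\Phi=P_1(E_{12}+E_{34})+P_2E_{23}+P_0E_{41}$, where $P_1=\sqrt3e^{\al_1(w)}$, $P_2=2e^{\al_2(w)}$ and $P_0=z^ke^{\al_0(w)}$. The function $v=\al_1(w)-\al_2(w)$ satisfies
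\[
2v_{z\zb}=4P_1^2-3P_2^2-|P_0|^2=3P_2^2(e^{2v}-1)-|P_0|^2 .
\]
At infinity $P_1/P_2\to1$, so $v$ is positive there. By the equation, $v$ has no negative minimum. Hence $4P_1^2\ge3P_2^2$. (Inequalities of this type are due to Dai and Li \cite{DL}.)

Put $Y_-=E_{31}-E_{42}$ and $Y_+=E_{13}-E_{24}$. These span the part of $\kk$ of height $2$ modulo $4$, which is preserved by $\cL$. The derivative $\dot\chi=\partial_a\chi|_{a=b=0}$ is the bounded solution of
\[
\cL\dot\chi=z^2[\Ad(e^w)e^*,\Phi^*]
=z^2\Big(\frac{4P_1^2-3P_2^2}{P_1P_2}\,Y_--\frac{3\bar P_0}{P_1}\,Y_+\Big).
\]
The $Y_+$-component of $VY_-$ is $\bar P_0P_2$. Let $z=\rho e^{i\vartheta}$. By uniqueness and rotational symmetry,
\[
\dot\chi=-s_-(\rho)e^{2i\vartheta}Y_-+s_+(\rho)e^{(2-k)i\vartheta}Y_+ ,
\]
and the equation becomes
\begin{align*}
(-\tfrac14\Delta+W_-)s_--|P_0|P_2\,s_+&=\rho^2(4P_1^2-3P_2^2)/(P_1P_2),\\
(-\tfrac14\Delta+W_+)s_+-|P_0|P_2\,s_-&=3\rho^2|P_0|/P_1 .
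\end{align*}
Here $W_\pm$ is the corresponding diagonal entry of $V$ plus the non-negative angular term of (\ref{lin}). In particular $W_-=\rho^{-2}+O(1)$ at $\rho=0$.

The coefficients are real, so $s_\pm$ are real. The potential matrix is positive definite, its off-diagonal entries are non-positive, and the right sides are non-negative. Hence $\min(s_-,0)^2+\min(s_+,0)^2$ is subharmonic on $\C^*$. It is bounded and vanishes at $0$, so $s_\pm\ge0$.

Write $s_-=\rho^2\tau$, where $\tau$ is smooth and even. Then $\tau''+5\tau'/\rho\le C\tau$ on bounded intervals. By the strong maximum principle in $\mathbb R^6$, either $\tau(0)>0$ or $\tau=0$ identically. In the latter case the first equation gives $s_+=0$, which contradicts the second. So $\tau(0)>0$.

Now restrict to $y=0$. There $w=w(0)$, and the $Y_+$-component of $\dot\chi$ vanishes because $2-k<0$. Therefore $U=1+\gamma'az^2Y_-+O(a^2)$ with $\gamma'\ne0$. The limiting oper has matrix $\theta-2\gamma'azY_-+O(a^2)$. Since $[e,e_0]=\sqrt3Y_-$, the substitution $\Psi=(1+\frac2{\sqrt3}\gamma'aze_0)\tilde\Psi$ gives the stated form, with $\gamma=-2\gamma'/\sqrt3$.
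\end{proof}

If $\hbar$ is restored, the new term in the quartic differential is $\hbar^2\gamma a$.

\section{Cyclic Higgs fields on other curves}\label{other}

Let $Y$ and $q$ be as in Lemma \ref{exist}, and assume that at least one pole has order greater than $h$. These poles are the irregular singular points. In this section $w$ is the solution of (\ref{toda}) for the differential $R^hq$. Then $H_R=R^{-2x_0}e^{2w}$, and $\nabla_R$ is
\begin{equation}\label{cyc}
\begin{aligned}
\Psi_z&=(e+qe_0-2w_z)\Psi,\\
\Psi_\zb&=\Big(\sum_{i\ge1}e^{2\al_i(w)}e_i^*+R^{2h}\bar q\,e^{2\al_0(w)}e_0^*\Big)\Psi .
\end{aligned}
\end{equation}
The case $Y=\C$ is contained in Theorem \ref{plane}. Otherwise $Y$ is hyperbolic or $Y=\C^*$.

\begin{theorem}\label{curves} {\em (Conformal limit for cyclic Higgs fields)}
As $R\to0$, $\nabla_R$ converges smoothly on compact subsets of $Y$ to the following oper.

\no(i) If $Y$ has the complete hyperbolic metric $\mu^2|dz|^2$, normalized by $(\log\mu)_{z\zb}=\mu^2$, the limit is
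\[
\Psi_z=\big(e+qe_0-2(\log\mu)_zx_0\big)\Psi,\qquad\Psi_\zb=\mu^2e^*\Psi .
\]

\no(ii) If $Y=\C^*$, the limit is $\Psi_s=(e+qe_0)\Psi$, $\Psi_{\bar s}=0$, in the coordinate $s=\log z$.

\no In both cases the monodromy, and the Stokes flags at all irregular singular points, converge to those of the oper.
\end{theorem}

The system in (i) is the oper with differential $q$ relative to the Fuchsian projective structure, in the gauge of \cite{DF}.

We prepare for the proof with a comparison principle. Write $v\succeq0$ if $v$ is a non-negative combination of the simple roots. We have $2x_0=\sum_{i\ge1}\nu_i\al_i$ and $\al_0\preceq0$. So $w$ satisfies
\begin{equation}\label{super}
2w_{z\zb}\preceq\sum_{i\ge1}\nu_ie^{2\al_i(w)}\al_i ,
\end{equation}
and equality holds for $x_0\log\mu$ whenever $(\log\mu)_{z\zb}=\mu^2$.

\begin{lemma}\label{compare}
(i) Suppose that, on a compact domain, $w$ satisfies (\ref{super}) and $w'$ satisfies it with equality. If $w\succeq w'$ on the boundary, then $w\succeq w'$ everywhere.

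\no(ii) If $v\succeq-Mx_0$ and $\al_i(v)\le M$ for all $i\ge1$, where $M\geq0$, then $|v|\le CM$.
\end{lemma}

\begin{proof}
(i) Let $m$ be least such that $w+mx_0-w'=\sum\delta_j\al_j$ has all $\delta_j\ge0$. If $m>0$, some $\delta_i$ vanishes at an interior point. Distinct simple roots have non-positive inner product, so $\al_i(w)+m\le\al_i(w')$ at that point. Then (\ref{super}) gives $(\delta_i)_{z\zb}<0$, which is impossible at a minimum.

(ii) Put $v'=v+Mx_0=\sum\delta_j\al_j$. Then $|v'|^2=\sum\delta_j\al_j(v')\le CM|v'|$.
\end{proof}

\no{\em Proof of Theorem \ref{curves}.}

\no{\em Convergence when $Y$ is hyperbolic.}
At each puncture $\mu=o(|q|^{1/h})$, so Lemma \ref{upper}(ii) gives $w\succeq x_0\log\mu$ near the punctures. By Lemma \ref{compare}(i),
\begin{equation}\label{lower}
w\succeq x_0\log\mu\quad\text{on }Y.
\end{equation}
With Lemmas \ref{upper}(i) and \ref{compare}(ii), this bounds $w$ on compact sets, uniformly for $R\le1$.

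Any limit $w_0$ of a subsequence satisfies (\ref{lower}), and satisfies (\ref{super}) with equality. Lift $w_0$ to the unit disc. Lemma \ref{compare}(i) gives $x_0\log\big(\rho/(\rho^2-|z|^2)\big)\succeq w_0$ on $|z|<\rho$, for each $\rho<1$. Letting $\rho\to1$ we find $w_0=x_0\log\mu$. So $w$ converges smoothly to $x_0\log\mu$, and (\ref{cyc}) gives the limit in (i).

\no{\em Convergence when $Y=\C^*$.}
We may assume that $z=\infty$ is irregular. We use the coordinate $s$, and put $L=\log(1/R)$.

Choose $C_1$ large. For small $R$, Lemma \ref{upper}(ii) gives $w\succeq0$ on $\re s=C_1L$. On $\re s\le C_1L$ we compare $w$ with $x_0\log\mu$, where $\mu^{-1}=2(C_1L+1-\re s)$. At $z=0$ the comparison holds as before. We obtain $w\succeq-x_0\log(CL)$ for $|\re s|\le L$.

Next choose $\kappa\in(0,1)$ so small that $R^2|q|^{2/h}\le R$ for $|\re s|\le2\kappa L$ and small $R$. Lemma \ref{upper}(i), on discs of radius $\kappa L$, gives $\cE\le CL^{-2}$ for $|\re s|\le\kappa L$. By Lemma \ref{compare}(ii), $w+x_0\log L$ is bounded there, and its Laplacian is $O(L^{-2})$. Hence
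\begin{equation}\label{cyl}
|w_s|\le C/L\qquad(|\re s|\le\kappa L/2).
\end{equation}
The higher derivatives tend to $0$ by elliptic estimates, and (\ref{cyc}) gives the limit in (ii). In both cases the monodromy converges.

\no{\em The Stokes flags.}
On a sector at an irregular singular point, take the coordinate $\xi$ with $q=d\xi^h$. Then (\ref{cyc}) has the form (\ref{model}), with $|\beta|\le C(|w_\xi|+\cE)|d\xi|$. Lemma \ref{upper}(i), on discs of radius $|\xi|/2$, gives
\begin{equation}\label{ebound}
\cE\le C(|\xi|^{-2}+R^2).
\end{equation}
We claim that, for large $|\xi|$ and uniformly in small $R$,
\begin{equation}\label{grad}
|w_\xi|\le C\big(|\xi|^{-1}\log|\xi|+R\big).
\end{equation}

If $R|\xi|\ge2$, this is Lemma \ref{upper}(ii) in the coordinate $R\xi$.

Suppose that $R|\xi|\le2$, and consider the disc of radius $|\xi|/4$ about $\xi$. By (\ref{ebound}), on this disc $|\Delta w|\le C|\xi|^{-2}$ and $\al_i(w)\le C$ for $i\ge1$. So (\ref{grad}) holds if $|w|\le C\log|\xi|$ on the disc.

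When $Y$ is hyperbolic, $\mu\ge c(|\xi|\log|\xi|)^{-1}$. The required bound then follows from (\ref{lower}) and Lemma \ref{compare}(ii).

When $Y=\C^*$ there are two possibilities. If $|\re s|\le\kappa L/2$, then (\ref{grad}) follows directly from (\ref{cyl}), since $|d\xi/ds|$ is comparable to $|\xi|$ and the change of coordinate adds $O(|\xi|^{-1})$ to $w_\xi$. Otherwise $\log|\xi|\ge cL$. In that case (\ref{ebound}) also gives $\al_0(w)\le hL+C$, so $|w|\le CL\le C\log|\xi|$. This proves the claim.

By (\ref{ebound}) and (\ref{grad}), Lemma \ref{flag} applies on one fixed set $\xi_0+\cC$, for all small $R$ and for the limiting oper. Its continuity statement shows that the Stokes flags converge. \qed

\end{document}
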